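# Kodaira's embedding theorem in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold of dimension $n$ is projective as soon as, for one $p$ with $0<p<n$, a rational cohomology class contains a Kähler current of bidegree $(p,p)$. The case $p=n-1$ solves the Oguiso–Peternell problem. We also show that projectivity is equivalent to polarizability of the abstract Hodge structure $H^{2p}(X,\mathbb Q)$, and that it follows from the existence of a submanifold with ample normal bundle. The last statement proves a conjecture of Peternell in a stronger form. The proofs extend the Calabi–Yau theorem and the Demailly–Păun criterion from $H^{1,1}$ to a real form of all of $H^2(X,\mathbb C)$.

## 1. Introduction

Throughout, $(X,\omega)$ is a connected compact Kähler manifold of dimension $n$, $\mathcal K$ is its Kähler cone, and $dd^c=i\partial\bar\partial$.

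Tosatti's note [T1] explains how the Calabi–Yau theorem produces Kähler currents, and how these lead to the numerical description of $\mathcal K$ by Demailly and Păun [DP]. The transcendental Morse inequality discussed there was recently proved in [T2]. Here we turn to the question behind the notion of a Kähler current: which positivity conditions on a rational class force $X$ to be algebraic?

A current $S$ of bidimension $(d,d)$ is *strongly positive* if $\int S\wedge\eta\ge0$ for every smooth $(d,d)$-form $\eta$ whose restriction to each complex $d$-plane is nonnegative. Currents of integration over subvarieties are strongly positive. A *Kähler $(p,p)$-current* is a closed $(p,p)$-current $T$ such that $T-\varepsilon\omega^p$ is strongly positive for some $\varepsilon>0$.

### Previously known results

**Bidegree $(1,1)$.** If a rational class contains a Kähler form, then $X$ is projective, by Kodaira's theorem. A Kähler current suffices, by the theorems of Ji–Shiffman [JS] and Moishezon.

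**Bidegree $(n-1,n-1)$.** The Oguiso–Peternell problem [OP2, Problem 0.1] asks how algebraic $X$ must be if the dual cone $\mathcal K^\vee\subset H^{n-1,n-1}(X,\mathbb R)$ has a rational interior point. Surfaces with this property are projective (Huybrechts [H], Oguiso–Peternell [OP1]). Lin [Li] proved that the Albanese torus of such an $X$ is projective, and that $X$ is projective if it is Ricci-flat. Partial results for threefolds are in [OP2, Li]. To my knowledge the problem was open in every dimension $n\ge3$, and no such criterion was known in the intermediate bidegrees.

**Ample normal bundles.** Suppose $X$ contains a submanifold $Z$ of positive dimension with ample normal bundle. Peternell conjectured that the algebraic dimension of $X$ is at least $\dim Z+1$ [Pe, Conjecture 1.1]; see also [OP2, Problem 0.4]. He proved projectivity when $Z$ moves in a covering family, when $Z$ is uniruled, and when $X$ is hyperkähler of positive algebraic dimension. He considered projectivity in general very unlikely.

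### New results

**Theorem A.** *Fix $p$ with $1\le p\le n-1$. The following are equivalent.*

1. *$X$ is projective.*
2. *Some class in $H^{2p}(X,\mathbb Q)$ contains a Kähler $(p,p)$-current.*
3. *The rational Hodge structure $H^{2p}(X,\mathbb Q)$ is polarizable.*

The polarization in (3) need not be related to the cup product. In (2), strong positivity cannot be replaced by weak positivity (Section 7).

**Corollary B.** *For $n\ge2$ the following are equivalent.*

1. *$X$ is projective.*
2. *The interior of $\mathcal K^\vee$ contains a rational class.*
3. *Every nonzero nef class in $H^{1,1}(X,\mathbb R)$ has positive degree on some curve.*

**Theorem C.** *If $X$ contains a compact submanifold $Z$ with $0<\dim Z<n$ and ample normal bundle, then $X$ is projective.*

### Method

Call a complex 2-form *admissible* if it has the form
$$F=\alpha+\sigma-\bar\sigma,\qquad \alpha\text{ real of type }(1,1),\quad \sigma\text{ of type }(2,0).$$
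Separating real and imaginary parts and then types shows that $F$ is closed exactly when $\alpha$ is closed and $\sigma$ is closed and holomorphic. The classes of closed admissible forms fill the real vector space
$$W=H^{1,1}(X,\mathbb R)\oplus\{s-\bar s: s\in H^{2,0}(X)\},\qquad W\oplus iW=H^2(X,\mathbb C).$$
In Section 2 we define positivity of admissible forms, extending that of $(1,1)$-forms. Let $\mathcal C=\mathcal C(X)\subset W$ be the open convex cone of classes of closed positive admissible forms.

**Theorem D.** *Let $F$ be closed, admissible and positive, and let $\mu$ be a smooth positive volume form with $\int_X\mu=\int_XF^n$. There is $\varphi\in C^\infty(X,\mathbb R)$ with*
$$F+dd^c\varphi>0,\qquad (F+dd^c\varphi)^n=\mu.$$

**Theorem E.** *A class $a\in\overline{\mathcal C}$ lies in $\mathcal C$ if and only if $\int_Za^{\dim Z}>0$ for every irreducible analytic subset $Z\subset X$ of positive dimension.*

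For $\sigma=0$ these are the theorems of Yau [Y] and Demailly–Păun [DP]. The advantage of $\mathcal C$ over $\mathcal K$ is its symmetry. By Theorem E it is invariant under a group $G$ determined by the rational Hodge structure on $H^2$. We show that $X$ is projective exactly when $G$ is compact, and that each hypothesis in Theorem A forces compactness.

Several ingredients are adapted from earlier work. The linear algebra is that of quaternionic Hermitian forms, as in Alesker–Verbitsky [AV], although $X$ carries no hypercomplex structure. The a priori estimates follow Yau and Aubin. Currents are produced by the method of Lamari [La], Chiose [Chi] and Popovici [Po], in the form of [T1, Theorem 2.3]. The gluing follows Błocki–Kołodziej [BK], as used by G. Chen [Che] and Song [S] for the $J$-equation. Twisting the real structure by the Weil operator comes from Deligne's criterion for polarizability [Del]. We do not use [T2], and we do not address the non-Kähler conjectures discussed in [T1].

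## 2. Linear algebra

Let $V$ be the real tangent space at a point, with complex structure $J$. Extend $J$ complex linearly to $V_{\mathbb C}=V\otimes\mathbb C$ and put $jv=J\bar v$. Then $j$ is antilinear and $j^2=-1$. Checking each type shows that a complex 2-form $F$ is admissible exactly when
$$F(ju,jv)=\overline{F(u,v)}.$$
In that case
$$h_F(u,v)=F(u,jv)$$
is a Hermitian form on $V_{\mathbb C}$, and $h_F(ju,jv)=\overline{h_F(u,v)}$.

We write $F>0$, or $F\ge0$, if $h_F$ is positive definite, or semidefinite. For a $(1,0)$-form $\eta$,
$$h_{i\eta\wedge\bar\eta}(v,v)=|\eta(v)|^2+|\eta(jv)|^2. \tag{2.1}$$
On $V^{1,0}$ the form $h_F$ is the usual Hermitian form of $\alpha=F^{1,1}$. So the definition agrees with the usual one for $(1,1)$-forms, and $F>0$ implies $\alpha>0$. Holomorphic pullback preserves semipositivity, and restriction to a complex subspace preserves positivity.

**Lemma 2.1.** *Let $F$ and $B$ be admissible, with $F>0$. There are an $h_F$-orthonormal basis $e_1,je_1,\dots,e_n,je_n$ of $V_{\mathbb C}$ and real numbers $b_k$ such that*
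$$F=\sum\theta_k,\qquad B=\sum b_k\theta_k,\qquad \theta_k=e_k^*\wedge(je_k)^*.$$
*Each $\theta_k$ is admissible and semipositive, and $\theta_k^2=0$.*

*Proof.* Write $h_B(u,v)=h_F(Au,v)$. The operator $A$ is self-adjoint and commutes with $j$. If $e$ is a unit eigenvector, so is $je$, with the same eigenvalue. We have $h_F(e,je)=-F(e,e)=0$ and $F(e,je)=1$. The orthogonal complement of $e,je$ is stable under $A$ and $j$, so we may continue by induction. The form $\theta_k$ is the pullback of $F$ by the orthogonal projection onto the span of $e_k,je_k$, and this projection commutes with $j$. ∎

We call the $b_k$ the eigenvalues of $B$ relative to $F$. Let $|\cdot|_F$ denote the norms induced by $h_F$. For a complex 2-form we use the normalization $|B|_F^2=\sum_{r<s}|B(v_r,v_s)|^2$, where $(v_r)$ is orthonormal. For admissible $B$, Lemma 2.1 gives $(F+tB)^n=\prod(1+tb_k)\,F^n$ and
$$\Lambda_FB:=\frac{nB\wedge F^{n-1}}{F^n}=\sum b_k=\tfrac12\operatorname{tr}_{h_F}h_B,\qquad |B|_F^2=\sum b_k^2. \tag{2.2}$$
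Taking eigenvalues relative to $\omega$ shows that $F^n$ is a positive volume form. The function $\log(F^n/\omega^n)$ has first derivative $\Lambda_FB$ and second derivative $-|B|_F^2$ in the direction $B$, so it is concave. We also have
$$0\le B\le(\Lambda_FB)F\ \text{ if }B\ge0,\qquad \Lambda_F(i\eta\wedge\bar\eta)=|\eta|_F^2. \tag{2.3}$$
The last identity follows from (2.1) and (2.2).

**Lemma 2.2.**

(a) *A product of $n$ admissible forms is real. It is nonnegative if all the factors are semipositive.*

(b) *If $F>0$, then $F^d$ restricts to a positive volume form on each complex $d$-plane.*

(c) *Let $\Theta$ be a product of $n-2$ positive admissible forms. If $B$ is admissible and $B\wedge\omega\wedge\Theta=0$, then $B^2\wedge\Theta\le0$.*

*Proof.* (a) The quotient $B^n/\omega^n$ is the product of the eigenvalues of $B$ relative to $\omega$. It is real, and nonnegative if $B\ge0$. Polarization gives the first claim. For the second, Lemma 2.1 reduces us to semipositive forms $\vartheta_1,\dots,\vartheta_n$ of square zero. Then $n!\,\vartheta_1\wedge\dots\wedge\vartheta_n=(\sum\vartheta_k)^n\ge0$.

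(b) The restriction of $F$ is a positive admissible form in dimension $d$.

(c) By Lemma 2.1, $B\mapsto B^n/\omega^n$ is a hyperbolic polynomial whose cone is $\{B>0\}$. By Gårding [G], the derivative of a hyperbolic polynomial along a vector of its cone is hyperbolic, with a cone containing the original one. Differentiating $n-2$ times shows that $t\mapsto(B+t\omega)^2\wedge\Theta$ has real roots. Its leading coefficient is positive and its linear coefficient vanishes, which gives the claim. ∎

We record a global consequence. Let $F_1,\dots,F_{n-1}$ be closed positive admissible forms on $X$. The $(n-1,n-1)$-component of their product is closed, because all type components of the $F_k$ are closed. It is strictly positive by (a), because $F_k\ge c\omega$ for some $c>0$. Therefore
$$u\longmapsto dd^cu\wedge F_1\wedge\dots\wedge F_{n-1} \tag{2.4}$$
is a real, self-adjoint elliptic operator. Its kernel consists of the constants, and its image consists of the real top forms of integral zero.

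## 3. Proof of Theorem D

For $n=1$ the equation is linear, so let $n\ge2$. We use the continuity method with right-hand sides $(1-t)F^n+t\mu$. Openness follows from the properties of (2.4). It remains to estimate a smooth solution of
$$\tilde F=F+dd^c\varphi>0,\qquad \tilde F^n=e^f\omega^n,\qquad\sup\varphi=-1,$$
where $f$ ranges in a bounded subset of $C^\infty(X)$. Below, $c$ and $C$ are uniform positive constants.

**Uniform estimate.** We have $\tilde F^n-F^n=dd^c\varphi\wedge\Theta$, where $\Theta$ is the $(n-1,n-1)$-component of $\sum_k\tilde F^k\wedge F^{n-1-k}$. This form is closed, and $\Theta\ge c\,\omega^{n-1}$ by Lemma 2.2(a). Multiplying by $|\varphi|^q$ and integrating by parts gives
$$\int_X\big|\partial|\varphi|^{(q+1)/2}\big|^2\,\omega^n\le C(q+1)\int_X|\varphi|^q\,\omega^n\qquad(q\ge1).$$
Since $\alpha+dd^c\varphi>0$, Green's formula bounds $\|\varphi\|_{L^1}$. The case $q=1$ and the Poincaré inequality then bound $\|\varphi\|_{L^2}$. Moser iteration gives $|\varphi|\le C$.

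**Second order estimate.** Write $\Lambda=\Lambda_{\tilde F}$ and $Lu=\Lambda(dd^cu)$. Let $\lambda_k$ be the eigenvalues of $\tilde F$ relative to $\omega$, and put
$$\tau=\sum\lambda_k=\operatorname{tr}_\omega(\alpha+dd^c\varphi).$$
Since $\prod\lambda_k=e^f$ and $\Lambda\omega=\sum\lambda_k^{-1}$,
$$\tau\ge c,\qquad \tau\,\Lambda\omega\ge1,\qquad \tau\le e^f(\Lambda\omega)^{n-1}. \tag{3.1}$$

Let $\nabla$ be the Levi-Civita connection of $\omega$. It commutes with $j$, so differentiation in real directions preserves admissibility. Work at the centre of normal coordinates, where $\omega=i\sum dz_k\wedge d\bar z_k$. Put $\Delta=\frac12\sum(\nabla_k\nabla_{\bar k}+\nabla_{\bar k}\nabla_k)$. Differentiating the equation twice in each real coordinate direction and summing gives
$$\Delta f=\Lambda(\Delta\tilde F)-\tfrac12\sum_k\big(|\nabla_k\tilde F|_{\tilde F}^2+|\nabla_{\bar k}\tilde F|_{\tilde F}^2\big).$$
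The antilinear isometry $B\mapsto\overline{B(j\cdot,j\cdot)}$ exchanges $\nabla_k\tilde F$ and $\nabla_{\bar k}\tilde F$. Hence
$$\Delta f=\Lambda(\Delta\tilde F)-N,\qquad N=\sum_k|\nabla_k\tilde F|^2_{\tilde F}.$$

By the Weitzenböck formula, $\Delta dd^c\varphi-dd^c\Delta\varphi$ is a contraction of $dd^c\varphi$ with the curvature of $\omega$. So the admissible form $\Delta\tilde F-dd^c\tau$ lies between $-C\tau\omega$ and $C\tau\omega$. With (3.1) this gives
$$L\tau\ge N-C\tau\,\Lambda\omega. \tag{3.2}$$

We claim that
$$|\partial\tau|^2_{\tilde F}\le\tau N. \tag{3.3}$$
Write $\alpha+dd^c\varphi=i\sum g_{k\bar l}\,dz_k\wedge d\bar z_l$, and define covectors on $V_{\mathbb C}$ by
$$\eta_k(v)=-i(\nabla_k\tilde F)(v,\partial_{\bar k}).$$
Since $\alpha$ is closed, $\eta_k(\partial_l)=\nabla_kg_{l\bar k}=\nabla_lg_{k\bar k}$. Since $\sigma$ is holomorphic, $\nabla_k\bar\sigma=0$, and so $\eta_k(\partial_{\bar l})=0$. Thus $\partial\tau=\sum\eta_k$ on all of $V_{\mathbb C}$.

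Contraction with a unit vector does not increase the norm of a 2-form, and $|\partial_{\bar k}|^2_{\tilde F}=g_{k\bar k}$. Hence
$$|\eta_k|_{\tilde F}\le g_{k\bar k}^{1/2}\,|\nabla_k\tilde F|_{\tilde F}.$$
Summing over $k$ and applying Cauchy–Schwarz proves (3.3).

By (2.3), (3.2) and (3.3),
$$L\log\tau=\frac{L\tau}{\tau}-\frac{|\partial\tau|^2_{\tilde F}}{\tau^2}\ge-C\Lambda\omega.$$
Also $L\varphi=n-\Lambda F\le n-c\Lambda\omega$. For a large uniform constant $A$, it follows that $\Lambda\omega\le C$ at a maximum point of $\log\tau-A\varphi$. By (3.1) and the uniform estimate, $\tau\le C$ on $X$. The equation then gives $c\omega\le\tilde F\le C\omega$.

**Higher estimates.** In a coordinate ball, the values of $\tilde F$ lie in a fixed compact set $\mathcal P$ of positive admissible forms with constant coefficients. By concavity of $\log(F^n/\omega^n)$, the function $\varphi$ solves
$$\inf_{P\in\mathcal P}\Big\{\Lambda_P(dd^c\varphi)+\Lambda_PF-n-\log\frac{e^f\omega^n}{P^n}\Big\}=0.$$
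The operators $u\mapsto\Lambda_P(dd^cu)$ have constant coefficients and are uniformly elliptic as real operators. The other terms are uniformly Lipschitz. The Evans–Krylov–Caffarelli estimate for concave uniformly elliptic equations [CC, Theorems 6.6 and 8.1] bounds the second derivatives of $\varphi$ in a Hölder norm. Schauder estimates for the original equation bound all higher derivatives. This proves closedness, and Theorem D. ∎

## 4. Proof of Theorem E

In the next two results, $(Y,\omega)$ is any connected compact Kähler manifold, of dimension $m\ge1$.

Let $\mathcal A$ be the real vector bundle of admissible forms on $Y$. A section $Q$ of $\mathcal A^*$ is *nonnegative* if $Q(B)\ge0$ whenever $B\ge0$. For a distributional section $T$ of $\mathcal A$, write $T\ge0$ if $\int Q(T)\,\omega^m\ge0$ for all smooth nonnegative $Q$.

This condition implies that $T^{1,1}$ is a positive current, and it is preserved by weak limits. It is also preserved by convolution in a holomorphic chart, where the cone of semipositive forms is constant.

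### Construction of a current

**Proposition 4.1.** *Let $F$ be closed and admissible, with $[F]\in\overline{\mathcal C(Y)}$ and $\int_YF^m>0$. There are $\delta>0$ and a quasi-plurisubharmonic function $\psi$ with $F+dd^c\psi\ge\delta\omega$.*

*Proof.* Suppose first that $F>0$. We show that one can take
$$\delta=\frac{\int F^m}{m\int F^{m-1}\wedge\omega}. \tag{4.1}$$
Let $\mathcal S$ be the space of smooth sections $Q$ of $\mathcal A^*$ such that $\int Q(dd^cu)\,\omega^m=0$ for every smooth real $u$. It contains $\Lambda_\omega$. We claim that
$$\int Q(F-\delta\omega)\,\omega^m\ge0\quad\text{for every nonnegative }Q\in\mathcal S. \tag{4.2}$$

By adding a small multiple of $\Lambda_\omega$ and rescaling, we may assume that $Q(\omega)>0$ and $\int Q(\omega)\omega^m=\int F^m=:I$. Theorem D gives $\tilde F=F+dd^c\varphi>0$ with $\tilde F^m=Q(\omega)\omega^m$. By (2.3), $Q(\omega)\le(\Lambda_{\tilde F}\omega)\,Q(\tilde F)$. Cauchy–Schwarz now gives
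$$I^2\le\int Q(\tilde F)\,\omega^m\cdot\int(\Lambda_{\tilde F}\omega)\,Q(\omega)\,\omega^m=\int Q(F)\,\omega^m\cdot m\int F^{m-1}\wedge\omega.$$
This is (4.2).

Every smooth section of $\mathcal A^*$ lies between two multiples of $\Lambda_\omega\in\mathcal S$. By the M. Riesz extension theorem, the functional in (4.2) extends from $\mathcal S$ to a positive functional on all smooth sections. This extension is a current $T\ge0$.

The difference $T-(F-\delta\omega)$ annihilates $\mathcal S$. By Hahn–Banach it lies in the weak closure of the real $dd^c$-exact currents. That space is weakly closed, by the $\partial\bar\partial$-lemma. Thus $T=F-\delta\omega+dd^c\psi$, and $\psi$ is quasi-plurisubharmonic because $T^{1,1}\ge0$.

In general, apply this to positive representatives of $[F+\varepsilon\omega]\in\mathcal C(Y)$. They differ from $F+\varepsilon\omega$ by $dd^c$-exact forms. The constants (4.1) stay above some $\delta>0$ as $\varepsilon\to0$, so we obtain $F+\varepsilon\omega+dd^c\psi_\varepsilon\ge\delta\omega$. Normalize $\sup\psi_\varepsilon=0$ and pass to an $L^1$ limit. ∎

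### Gluing

**Lemma 4.2.** *Let $F$ be a smooth admissible form on $Y$. Suppose $F+dd^c\psi\ge\delta\omega$, with $\delta>0$ and $\psi$ quasi-plurisubharmonic. Then there is a proper analytic subset $A\subset Y$ with the following property.*

*Let $A'\supset A$ be a proper analytic subset. Let $w\in C^\infty(Y)$ satisfy $F+dd^cw>0$ on $U\setminus A'$ for some neighbourhood $U$ of $A'$. Then there is $\tilde w\in C^\infty(Y)$, equal to $w$ near $A'$, with $F+dd^c\tilde w>0$ on $Y\setminus A'$.*

*Proof.* Assume $\psi\le0$. Choose finitely many charts, each containing a closed coordinate ball $\overline{B^k_4}$ of radius 4, such that the unit balls $B_1^k$ cover $Y$. Let $\psi_{k,r}$ be the convolution of $\psi$, in the $k$-th chart, with a smooth radial probability kernel scaled to have support in $r/2\le|z|\le r$. For small $r$,
$$F+dd^c\psi_{k,r}\ge\tfrac34\delta\omega\quad\text{on }B_3^k.$$
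Put $t=|\log r|$.

*Step 1: comparison of charts.* We claim that, for a constant $C_0$ and all small $r$,
$$|\psi_{k,r}-\psi_{l,r}|\le C_0\,\frac{1+|\psi_{k,r}|}{t}\quad\text{on }\overline{B_2^k}\cap\overline{B_2^l}. \tag{4.3}$$
Choose a smooth $\rho$ such that $u=\psi+\rho$ is negative and plurisubharmonic on $B_4^k$. Fix $x$ in the overlap. In either chart, let $M(r)$ be the maximum of $u$ on $\overline{B}(x,r)$, and let $S(r)$ be its mean on $\partial B(x,r)$.

The function $M$ is negative, increasing and convex in $\log r$, for $r$ up to a fixed $r_0$. For fixed $K>1$ this gives
$$0\le M(Kr)-M(r)\le\frac{\log K}{\log(r_0/r)}\,|M(r)|.$$
The Poisson inequality, applied to $u-M(r)\le0$, gives
$$0\le M(r)-S(r)\le C\big(M(r)-M(r/2)\big).$$
So in either chart the convolution of $u$ at $x$ equals $M(r)(1+O(1/t))$.

A small ball in one chart lies between two balls of comparable radii in the other. Hence the two functions $M$ also agree up to a factor $1+O(1/t)$. Finally, convolution changes $\rho$ by $O(r)$. All these bounds are uniform in $x$, and (4.3) follows.

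*Step 2: choice of $A$.* Choose $\varepsilon>0$ and smooth functions $\chi_k$ with values in $[-\varepsilon,0]$, equal to $0$ on $B^k_1$ and to $-\varepsilon$ near $\partial B_2^k$, such that $dd^c\chi_k\ge-\frac14\delta\omega$. Put $c=\varepsilon/(8C_0)$ and
$$A=\{x:\nu(\psi,x)\ge c\},$$
where $\nu(\psi,x)=\lim_{r\to0}\psi_{k,r}(x)/\log r$ is the Lelong number. By Siu's theorem, $A$ is a proper analytic subset.

*Step 3: gluing.* Given $A',U,w$, choose an open set $U'$ with $A'\subset U'\Subset U$. Choose $\ell\le0$, smooth off $A'$ and tending to $-\infty$ along $A'$, with $dd^c\ell\ge-\frac14\delta\omega$. A small multiple of a quasi-plurisubharmonic function with logarithmic poles on $A'$ will do [DP, Lemma 2.1].

For all small $r$,
$$\psi_{k,r}\ge-ct-C\quad\text{on }\overline{B_2^k}\setminus U'. \tag{4.4}$$
Indeed, let $u_r$ be the convolution of the function $u$ from Step 1. The continuous functions $(u_r-u_{r_0})/\log(r/r_0)$ decrease to $\nu(\psi,\cdot)$ as $r\downarrow0$. On the compact set in (4.4) this limit is less than $c$, so the functions are eventually less than $c$ on the whole set.

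Consider the functions
$$v_k=\psi_{k,r}+\chi_k+\ell\ \text{ on }\overline{B_2^k},\qquad v_0=w-2ct\ \text{ on }\overline{U'}.$$
Each satisfies $F+dd^cv>0$ off $A'$. We check that, for large $t$, at every boundary point $x$ of one of these domains, another of the functions is defined near $x$ and is larger by at least $\varepsilon/2$. Choose $l$ with $x\in B_1^l$.

* If $x\in\partial U'$, then $v_l-v_0\ge ct-C$ at $x$, by (4.4).
* If $x\in\partial B_2^k\setminus A'$ and $\psi_{k,r}(x)\ge-3ct$, then (4.3) gives $v_l-v_k\ge\varepsilon-C_0(1+3ct)/t\ge\varepsilon/2$ at $x$.
* Every other point $x\in\partial B_2^k$ lies in $U'$, by (4.4) or because $x\in A'$. There $v_0-v_k\ge ct-C$.

Fix such a $t$. The regularized maximum $v$ of these functions, with parameter less than $\varepsilon/4$, is well defined and smooth off $A'$ [D3, I.5.18–5.19]. Near $A'$ it equals $v_0$, since $\ell\to-\infty$.

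At each point off $A'$, the form $dd^cv$ is a convex combination of the forms $dd^cv_k$, including $k=0$, plus a semipositive $(1,1)$-form. Hence $F+dd^cv>0$ off $A'$. Take $\tilde w=v+2ct$. ∎

### End of the proof

Necessity in Theorem E follows from Lemma 2.2(b). For sufficiency, let $F$ be a closed admissible representative of $a$. We prove the following statement, whose case $Z=X$ is the theorem.

> For every closed analytic subset $Z\subset X$ there is $w\in C^\infty(X)$ such that the form $F+dd^cw$ on $X$ is positive at every point of $Z$.

This is clear for finite sets. We argue by induction on $\dim Z$, and then on the number of components of maximal dimension.

Let $Z_1$ be such a component. Let $\pi:Y\to Z_1$ be a resolution, with $Y$ Kähler, that is an isomorphism over the regular part. Pullback preserves semipositivity, so $\pi^*a\in\overline{\mathcal C(Y)}$. Its top self-intersection is positive by hypothesis. Proposition 4.1 and Lemma 4.2, applied to $\pi^*F$, give a proper analytic subset $A\subset Y$.

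Let $Z'$ be the union of $\pi(A)$, the singular set of $Z$, and the components of $Z$ other than $Z_1$. By induction there is $w'\in C^\infty(X)$ with $F+dd^cw'>0$ near $Z'$. Put $A'=\pi^{-1}(Z')$. Then $\pi$ identifies $Y\setminus A'$ with $Z\setminus Z'$, which is a closed submanifold of $X\setminus Z'$.

Apply Lemma 4.2 to $\pi^*w'$ to get $\tilde w$. The function $\tilde w-\pi^*w'$ has compact support in $Z\setminus Z'$. Extend it to a smooth function with compact support in $X\setminus Z'$, and add $w'$. We obtain $w''$ such that $F''=F+dd^cw''$ is positive near $Z'$ and has positive restriction to $Z\setminus Z'$.

It remains to correct the normal directions. The set $K$ of points of $Z$ at which $F''$ is not positive is a compact subset of $Z\setminus Z'$. Put
$$q=\sum_k\zeta_k\sum_l|f_{kl}|^2,$$
where $(\zeta_k)$ is a finite partition of unity and the $f_{kl}$ generate the ideal of $Z$ near $\operatorname{supp}\zeta_k$. At points of $Z$,
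$$dd^cq=\sum_{k,l}\zeta_k\, i\,df_{kl}\wedge d\bar f_{kl}\ge0.$$
At points of $K$ the kernel of $h_{dd^cq}$ is $TZ\otimes\mathbb C$, by (2.1), and $h_{F''}$ is positive on this kernel. By compactness, $F''+b\,dd^cq>0$ on $K$ for a large constant $b$. It is also positive on the rest of $Z$. Take $w=w''+bq$. ∎

## 5. Proof of Theorem A and Corollary B

The circle $|z|=1$ acts on $H^*(X,\mathbb C)$ by ring automorphisms, multiplying $H^{r,s}$ by $z^{r-s}$. Let $\mathsf C$ be the Weil operator, which is the action of $z=i$. Then
$$W=\{a\in H^2(X,\mathbb C):\bar a=\mathsf Ca\}.$$

Call a polynomial on $H^2(X,\mathbb C)$ a *Hodge polynomial* if it has rational coefficients in a basis of $H^2(X,\mathbb Q)$ and is invariant under the circle. For example, a rational class $\gamma$ of type $(n-d,n-d)$ defines the Hodge polynomial $a\mapsto\gamma\cdot a^d$. In particular $a\mapsto\int_Za^{\dim Z}$ is a Hodge polynomial for every irreducible analytic subset $Z$.

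Every Hodge polynomial is real on $W$, since for $a\in W$
$$\overline{P(a)}=P(\bar a)=P(\mathsf Ca)=P(a).$$
Let $G$ be the identity component of the subgroup of $GL(W)$ preserving all Hodge polynomials. It is a closed subgroup.

**Proposition 5.1.** *The group $G$ preserves $\mathcal C$.*

*Proof.* Let $a\in\mathcal C$. The set $\{g\in G:ga\in\mathcal C\}$ is open and contains the identity. If $g$ lies in its closure, then $ga\in\overline{\mathcal C}$ and
$$\int_Z(ga)^{\dim Z}=\int_Za^{\dim Z}>0$$
for every irreducible $Z$ of positive dimension. By Theorem E, $ga\in\mathcal C$. So the set is also closed, and it equals $G$. ∎

**Lemma 5.2.** *For $a\in\mathcal C$, the numbers $s_k=a^k\cdot[\omega]^{n-k}$ are positive and satisfy $s_k^2\ge s_{k-1}s_{k+1}$ for $1\le k\le n-1$.*

*Proof.* Let $F>0$ represent $a$. Positivity follows from Lemma 2.2(a). Put
$$\Theta=F^{k-1}\wedge\omega^{n-k-1},\qquad B=F-\frac{s_k}{s_{k-1}}\,\omega.$$
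Then $\int B\wedge\omega\wedge\Theta=0$. By (2.4) there is a real function $u$ with $(B+dd^cu)\wedge\omega\wedge\Theta=0$. Lemma 2.2(c) gives
$$0\ge\int(B+dd^cu)^2\wedge\Theta=s_{k+1}-\frac{s_k^2}{s_{k-1}}.\qquad∎$$

**Proposition 5.3.** *Fix $1\le d\le n-1$. The following are equivalent.*

(a) *The function $a\mapsto a^d\cdot[\omega]^{n-d}$ is bounded on the orbit $G[\omega]$.*

(b) *$G$ is compact.*

*These conditions imply that $X$ is projective.*

*Proof.* Clearly (b) implies (a). Assume (a). On the orbit, $s_n=[\omega]^n$ is constant. Lemma 5.2 gives
$$s_d^{\,n-1}\ge s_1^{\,n-d}\,s_n^{\,d-1}.$$
Since $d<n$, it follows that $s_1$ is bounded on the orbit.

For $F\ge0$ we have $|F|_\omega\le\Lambda_\omega F$, by (2.2). Integrating gives, for any fixed norm on $W$,
$$\|a\|\le C\,a\cdot[\omega]^{n-1}\qquad(a\in\mathcal C). \tag{5.1}$$
For all $b$ near $0$ in $W$, the classes $[\omega]\pm b$ lie in $\mathcal C$. So do their images under any $g\in G$, and these images add up to $2g[\omega]$. By (5.1), $gb$ is bounded independently of $g$. Thus $G$ is a bounded closed subgroup of $GL(W)$, and it is compact.

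Now assume (b), and average with respect to the Haar probability measure:
$$a_0=\int_Gg[\omega]\,dg.$$
This class is fixed by $G$. It lies in the convex hull of a compact subset of $\mathcal C$, hence in $\mathcal C$.

Let $\mathfrak g$ be the space of endomorphisms $\xi$ of $H^2(X,\mathbb C)$ such that $dP_a(\xi a)=0$ for all $a$ and all Hodge polynomials $P$. This is a system of linear equations in $\xi$, and we use three facts about it.

* In a basis of $W$ its coefficients are real. So $\mathfrak g=\operatorname{Lie}(G)\otimes\mathbb C$, and $\mathfrak g$ annihilates $a_0$.
* In a basis of $H^2(X,\mathbb Q)$ its coefficients are rational. So the common kernel of $\mathfrak g$ is $R\otimes\mathbb C$ for a subspace $R\subset H^2(X,\mathbb Q)$.
* The infinitesimal generator of the circle action lies in $\mathfrak g$. So $R\otimes\mathbb C\subset H^{1,1}(X)$.

Thus $a_0\in\mathcal C\cap H^{1,1}(X)=\mathcal K$. In particular $a_0$ is real, so it lies in $R\otimes\mathbb R$. Every element of $R$ close enough to $a_0$ is a rational Kähler class. By Kodaira's theorem, $X$ is projective. ∎

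**Proof of Theorem A.** If $X$ is projective, the $p$-th power of a Hodge metric gives (2). The Lefschetz decomposition and the Hodge–Riemann relations give (3).

Assume (2). Let the rational class $\gamma$ contain $S+\varepsilon\omega^p$, with $S$ closed and strongly positive. Put $d=n-p$. By Proposition 5.1, each $a\in G[\omega]$ has a positive representative $F$. By Lemma 2.2(b), the $(d,d)$-component of $F^d$ is positive on every complex $d$-plane, so $\int S\wedge F^d\ge0$. Since $G$ preserves $\gamma\cdot a^d$,
$$\gamma\cdot[\omega]^d=\gamma\cdot a^d=\int S\wedge F^d+\varepsilon\,a^d\cdot[\omega]^{p}\ \ge\ \varepsilon\,a^d\cdot[\omega]^{n-d}.$$
By Proposition 5.3, $G$ is compact and $X$ is projective.

Assume (3). A polarization is a rational symmetric bilinear form $q$ on $H^{2p}$, invariant under the circle, such that $\|b\|^2=q(\mathsf Cb,\bar b)$ is positive definite on $H^{2p}(X,\mathbb C)$. Then $P(a)=q(a^p,a^p)$ is a Hodge polynomial. For $a\in W$ we have $\overline{a^p}=\mathsf C(a^p)$, so $P(a)=\|a^p\|^2$. Hence $a^p$ is bounded on $G[\omega]$, and Proposition 5.3 applies with $d=p$. ∎

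The proof also shows that $X$ is projective if and only if $G$ is compact.

**Proof of Corollary B.** If $X$ is projective, a nonzero nef class has positive degree on a complete intersection curve. So (1) implies (3).

Assume (3). The set of nef classes of norm one is compact, and nef classes have nonnegative degree on all curves. Hence some finite sum of curves has positive degree on every nonzero nef class. Its class is a rational interior point of $\mathcal K^\vee$, which gives (2).

Assume (2), and let $\gamma$ be the rational class. Then $\gamma-\varepsilon[\omega]^{n-1}\in\mathcal K^\vee$ for some $\varepsilon>0$. For $a\in G[\omega]\subset\mathcal C$, the component $a^{1,1}$ is a Kähler class. Therefore
$$\gamma\cdot[\omega]=\gamma\cdot a=\gamma\cdot a^{1,1}\ge\varepsilon\,a\cdot[\omega]^{n-1}.$$
Proposition 5.3 with $d=1$ gives (1). ∎

## 6. Proof of Theorem C

Ottem [O] proved that a smooth curve with ample normal bundle in a projective manifold lies in the interior of the cone of curves. We prove a transcendental analogue, using currents in place of sections, and combine it with Corollary B. We need two results of Demailly.

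* **Mass concentration** ([D2, §6]; see also [T1, Theorem 1.3]). For a Kähler class $\kappa$ and a point $x$, there is a closed positive current in $\kappa$ with Lelong number at least $c_n(\kappa^n)^{1/n}$ at $x$. Here $c_n>0$ depends only on $n$.
* **Regularization** [D1]. A closed positive $(1,1)$-current is a limit of cohomologous currents $T_k\ge-\varepsilon_k\omega$ with analytic singularities, where $\varepsilon_k\to0$ and the Lelong numbers converge.

We may assume that $Z$ is connected. Let $N$ be its normal bundle. Since $\det N$ is ample, $Z$ is projective. Let $\pi:\tilde X\to X$ be the blow-up of $Z$, with exceptional divisor $E$ and projection $\rho:E\to Z$. If $Z$ is a divisor, then $\tilde X=X$ and $E=Z$. Put $\xi=c_1(\mathcal O_E(-E))$.

*The class $\xi$ is not pseudoeffective.* Choose an ample line bundle $A$ on $Z$ such that $\xi+\rho^*c_1(A)$ is ample. Choose $k\ge1$ such that $\operatorname{Sym}^kN\otimes A^{-1}$ is ample. If $\xi$ were pseudoeffective, then $k\xi+\rho^*c_1(A)$ would be big. For some $l\ge1$ we would then have
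$$H^0(Z,\operatorname{Sym}^{kl}N^*\otimes A^l)\ne0.$$
The dual of this bundle is a quotient of $(\operatorname{Sym}^kN\otimes A^{-1})^{\otimes l}$, so it is ample. But the dual of an ample bundle on a manifold of positive dimension has no nonzero section. This proves the claim.

Suppose now that $X$ is not projective. By Corollary B there is a nonzero nef class $\beta$ of degree zero on every curve. The nef class $\beta|_Z$ satisfies $\beta|_Z\cdot c_1(A)^{\dim Z-1}=0$. A closed positive current in it therefore has mass zero, so $\beta|_Z=0$.

Since $\beta\neq0$, we have $\beta\cdot[\omega]^{n-1}>0$, and so
$$(\beta+\varepsilon[\omega])^n\ge c\,\varepsilon^{n-1}.$$
Here and below, constants are positive and independent of $\varepsilon$. Fix $x\in Z$ and a point $y\in E$ above it. Demailly's two results give a closed positive current $T\in\beta+2\varepsilon[\omega]$ with analytic singularities such that
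$$\nu(T,x)\ge c\,\varepsilon^{1-1/n}. \tag{6.1}$$

Write $\pi^*T=\lambda[E]+T'$, where $\lambda\ge0$ is the generic Lelong number along $E$. Because the singularities are analytic, the local potentials of $T'$ are not identically $-\infty$ on $E$. So $T'|_E$ is a closed positive current. Since $\beta|_Z=0$, its class is
$$2\varepsilon\,\rho^*[\omega|_Z]+\lambda\xi.$$
The pseudoeffective cone of $E$ is closed and does not contain $\xi$. Hence $\lambda\le C\varepsilon$.

It follows that $T'|_E$ has mass $O(\varepsilon)$ with respect to a fixed Kähler metric on $E$. Its Lelong numbers are then $O(\varepsilon)$ as well. Lelong numbers do not decrease under pullback or restriction, so
$$\nu(T,x)\le\nu(\pi^*T,y)=\lambda+\nu(T',y)\le\lambda+\nu(T'|_E,y)\le C\varepsilon.$$
For small $\varepsilon$ this contradicts (6.1). ∎

## 7. Strong positivity is necessary in Theorem A

Consider the flat torus $\mathbb H^2/\mathbb Z^8$, with its standard complex structures $I,J,K$ and rational Kähler forms $\omega_I,\omega_J,\omega_K$. Let $L=xI+yJ+zK$, where the unit vector $(x,y,z)$ is not proportional to a rational vector. Let $X$ be the torus with complex structure $L$.

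Complete $L$ to a quaternionic triple $L,L',L''$. Then $\sigma=\omega_{L'}+i\omega_{L''}$ is a holomorphic 2-form on $X$, and
$$\Phi=\omega_I^2+\omega_J^2+\omega_K^2=\omega_L^2+\sigma\wedge\bar\sigma.$$
So $\Phi$ is a closed rational $(2,2)$-form, and $\Phi-\omega_L^2$ is nonnegative on every complex 2-plane.

However, $X$ is not projective. A rational Kähler class would have a constant rational Kähler representative. The orthogonal projection of this form onto the span of $\omega_I,\omega_J,\omega_K$ would be rational. It would also be a positive multiple of $\omega_L$, because $(1,1)$-forms are orthogonal to $\omega_{L'}$ and $\omega_{L''}$. This contradicts the choice of $(x,y,z)$.
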